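\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\operatorname{Id}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Failure of quasi-periodic homogenization]{Rotation numbers, fronts, and the failure of quasi-periodic homogenization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B27, 37E45, 34C27, 35F21}
\keywords{rotation number, quasi-periodic medium, Hamilton--Jacobi equation, front propagation, homogenization}

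\begin{document}

\begin{abstract}
By a theorem of Poincar\'e, the solutions of a scalar differential equation that is periodic in time and in space have a mean velocity. This remains true for almost periodic dependence on time, and it fails in some stationary random media. We settle the intermediate case of equations that are almost periodic in both variables, and the corresponding problem for moving fronts. We prove that:
\begin{itemize}
\item for any Diophantine frequency vectors in time and in space, each with at least two components, there is a $C^\infty$ quasi-periodic equation such that, for almost every phase, no solution has a mean velocity;
\item in every dimension, homogenization of the convex coercive equation $u_t+a(t/\eps,x/\eps)|Du|=0$ fails for some $C^\infty$ quasi-periodic speed $1\le a\le 3$;
\item for every positive Lipschitz almost periodic speed $a$, homogenization holds for $a+\mu$ for all but countably many constants $\mu>-\inf a$.
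\end{itemize}
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and history}
Let $\T=\R/\Z$. Fix $\omega\in\R^{d_1}$ and $\nu\in\R^{d_2}$, each with rationally independent components. A smooth real function $f$ on $\T^{d_1}\times\T^{d_2}$ and a \emph{phase} $z=(\theta,\varphi)$ in this torus determine the equation
\begin{equation}\label{ode}
\dot x=f(\theta+t\omega,\ \varphi+x\nu),\qquad x\in\R .
\end{equation}
The \emph{rotation number} of a solution is $\lim_{t\to+\infty}x(t)/t$, if the limit exists.

For $d_1=d_2=1$ the limit exists by Poincar\'e's theorem. It also exists whenever $d_2=1$; this is the fibred rotation number of Johnson and Moser \cite{JM} and Herman \cite{He}. The case $d_1=1$ leads to homeomorphisms of the line with almost periodic displacement. For these Kwapisz \cite{Kw} constructed a rotation number common to all orbits, except possibly those of rotation zero. Aliste-Prieto and J\"ager \cite{AJ} studied equations that are almost periodic in both variables, and characterized semiconjugacy to a translation flow by bounded deviation from linear motion. On the other hand, Bakhtin and Li \cite{BL}, building on work of Chaika and Krishnan \cite{CK}, found weakly mixing stationary random velocity fields whose trajectories have no mean velocity. To our knowledge it has remained open whether this can happen for typical phases of an almost periodic field.

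The question also arises in the homogenization of Hamilton--Jacobi equations. Ishii \cite{Is} proved homogenization for coercive almost periodic Hamiltonians that do not depend on time. Schwab \cite{Sc} proved it for convex Hamiltonians of superlinear growth that are stationary and ergodic in space and time. Neither theorem covers a front that moves with positive normal speed $a(t/\eps,x/\eps)$, that is, the problem
\begin{equation}\label{hj}
u^\eps_t+a\Big(\frac t\eps,\frac x\eps\Big)|Du^\eps|=0\quad\text{in }(0,\infty)\times\R^d,
\qquad u^\eps(0,\cdot)=u_0 .
\end{equation}
Here the Hamiltonian depends on time and grows only linearly. Jing, Souganidis and Tran \cite{JST} homogenized \eqref{hj} when $a$ is periodic in space and stationary ergodic in time. We show that periodicity in space cannot be relaxed to quasi-periodicity, even for smooth coefficients and Diophantine frequencies.

\subsection{Drifting phases}
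A vector $\omega$ is \emph{Diophantine} if there are $\gamma,\tau>0$ with $|k\cdot\omega|\ge\gamma|k|^{-\tau}$ for all nonzero integer vectors $k$. Almost every vector has this property.

For the application to \eqref{hj} we need to control all solutions in a large region at once.

\begin{definition}\label{def:drift}
For $c>0$, let $Z^\pm(f,c)$ be the set of phases with the following property. For every $\eps>0$ there is $\Lambda\ge1/\eps$ such that each solution of \eqref{ode} with $|x(0)|\le\Lambda/\eps$ satisfies
\begin{equation}\label{drift}
\pm\big(x(t)-x(0)\big)>ct-\eps\Lambda\qquad\text{for }0\le t\le\Lambda/\eps .
\end{equation}
\end{definition}

Taking $t=\Lambda$, we see that at a phase in $Z^+(f,c)$ every solution has $\limsup x(t)/t\ge c$. At a phase in $Z^-(f,c)$ every solution has $\liminf x(t)/t\le-c$.

\subsection{The main result}

\begin{theorem}\label{main}
Let $d_1,d_2\ge2$, let $\omega\in\R^{d_1}$ and $\nu\in\R^{d_2}$ be Diophantine, and let $0<c<1$. There is $f\in C^\infty(\T^{d_1}\times\T^{d_2})$ with $|f|\le1$ such that $Z^+(f,c)\cap Z^-(f,c)$ is a dense $G_\delta$ set of full Lebesgue measure. In particular, for almost every phase, every solution of \eqref{ode} satisfies
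\[
\liminf_{t\to+\infty}\frac{x(t)}t\le-c,\qquad \limsup_{t\to+\infty}\frac{x(t)}t\ge c .
\]
\end{theorem}

\begin{remark}
The theorem is sharp in three respects.
\begin{itemize}
\item[(1)] The oscillation is as close as we wish to the largest one permitted by $|f|\le1$.
\item[(2)] The statement is false for $d_2=1$, by \cite{He}.
\item[(3)] It cannot hold for all phases. Equation \eqref{ode} defines a flow on the torus, and $(x(t)-x(0))/t$ is a Birkhoff average of $f$ for this flow. Such averages converge almost everywhere for each invariant probability measure.
\end{itemize}
\end{remark}

\subsection{Fronts without an effective speed}
When $a$ is bounded and Lipschitz and $u_0$ is uniformly continuous, \eqref{hj} has a unique viscosity solution that is uniformly continuous on each strip $[0,t_0]\times\R^d$; see \cite{BC}. This is the solution we mean. With $f$ as in Theorem \ref{main}, put
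\begin{equation}\label{speed}
a_z(t,x)=2+f\big(\theta+t\omega,\ \varphi+(x_1-2t)\nu\big),\qquad x\in\R^d .
\end{equation}
This speed is smooth and quasi-periodic in $(t,x)$, and takes values in $[1,3]$. For $d_1=d_2=2$ it comes from a function on $\T^4$.

\begin{theorem}\label{fronts}
Let $d\ge1$ and $0<c<1$, and let $u^\eps$ solve \eqref{hj} with $a=a_z$ and $u_0(x)=x_1$. For almost every $z$, and for all $t>0$ and $x\in\R^d$,
\[
\liminf_{\eps\to0}u^\eps(t,x)\le x_1-(2+c)t,\qquad
\limsup_{\eps\to0}u^\eps(t,x)\ge x_1-(2-c)t .
\]
Thus $u^\eps$ converges at no point of $(0,\infty)\times\R^d$.
\end{theorem}

For comparison, Ziliotto's counterexample to homogenization \cite{Zi} uses a nonconvex Hamiltonian and a random medium. Here the Hamiltonian is convex and the medium is quasi-periodic.

\subsection{Homogenization outside a countable set}
The next theorem describes how rare this failure is. Almost periodicity is meant in the sense of Bohr, jointly in $(t,x)$.

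\begin{theorem}\label{positive}
Let $a$ be a Lipschitz almost periodic function on $\R\times\R^d$ with $\inf a>0$. For all but countably many $\mu>-\inf a$ there is a convex, positively homogeneous function $\overline H_\mu$ with the following property. For every uniformly continuous $u_0$, the solutions of \eqref{hj} with speed $a+\mu$ converge, uniformly on each strip $[0,t_0]\times\R^d$, to the solution of
\[
u_t+\overline H_\mu(Du)=0,\qquad u(0,\cdot)=u_0 .
\]
\end{theorem}

In our example the effective speed jumps at the exceptional value.

\begin{corollary}\label{jump}
Let $a=a_z$, where $z$ satisfies the conclusion of Theorem \ref{fronts}, and let $\mathbf e=(1,0,\dots,0)$. For the non-exceptional $\mu$ of Theorem \ref{positive}, we have $\overline H_\mu(\mathbf e)\ge2+c$ if $\mu>0$, and $\overline H_\mu(\mathbf e)\le2-c$ if $\mu<0$.
\end{corollary}

\subsection{The method}
We build $f$ in stages. At each stage the time axis is divided into cycles, and over a full cycle every solution returns to its starting point. A very small forcing, applied at marked moments of a cycle, carries the solutions to the right or to the left at nearly unit speed. We use this forcing to assemble much longer cycles, which respond in the same way to a far smaller forcing. Only a summable amount of speed is lost in passing from one scale to the next. The forcing is exponentially small, while its derivatives cost only polynomial factors, so the limit is smooth.

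Several ingredients have earlier sources. Hierarchical fields without an asymptotic direction appear in \cite{CK,BL}. Approximation by systems conjugate to trivial ones is the method of Anosov and Katok \cite{AK}. Long hyperbolic products are used to magnify small perturbations of smooth quasi-periodic cocycles by Young \cite{Yo} and by Wang and You \cite{WY}. A related magnification by conjugation is used by Berger, Gourmelon and Helfter \cite{BGH}. We use no theorem from these papers.

Section \ref{prelim} contains three lemmas, and Theorem \ref{main} is proved in \S\ref{proof}. Theorem \ref{fronts} is proved in \S\ref{sec:fronts}, and Theorem \ref{positive} and Corollary \ref{jump} in \S\ref{sec:positive}.

\section{Preliminaries}\label{prelim}

\subsection{A zero--one law}

\begin{lemma}\label{zeroone}
Each set $Z^\pm(f,c)$ is a $G_\delta$, and has measure $0$ or $1$.
\end{lemma}

\begin{proof}
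For fixed $\eps$ and $\Lambda$, condition \eqref{drift} is a strict inequality on a compact set of times and initial values. It is therefore open in $z$. It becomes stronger as $\eps$ decreases, so countably many $\eps$ suffice, and $Z^\pm(f,c)$ is a $G_\delta$.

The solutions at the phase $z+(s\omega,y\nu)$ are the functions $x(t+s)-y$, where $x$ is a solution at $z$. Since $f$ is bounded, this operation changes $x(0)$ and $x(t)-x(0)$ by amounts bounded in terms of $s$, $y$ and $f$. Such errors are absorbed by applying Definition \ref{def:drift} at $z$ with a smaller $\eps$. Hence $Z^\pm(f,c)$ is invariant under a dense group of translations of the torus, and its measure is $0$ or $1$.
\end{proof}

\subsection{Arithmetic}
Fix real numbers $\alpha,\beta$ such that $(1,\alpha)$ and $(1,\beta)$ are Diophantine. In the rest of this section, and in \S\ref{proof} except where stated, $\nu=(1,\beta)$. Lebesgue measure is denoted by $|\cdot|$.

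\begin{lemma}\label{arith}
There is an integer $\kappa\ge3$ such that the following hold for all large integers $X$.
\begin{itemize}
\item[\rm(a)] There is $k\in\Z^2$ with $|k|\le X^\kappa$ and $X\le 1/(k\cdot\nu)\le X^\kappa$.
\item[\rm(b)] There is a union $B\subset\T$ of at most $X^\kappa$ disjoint open intervals such that the sets $B+j\alpha$, $0\le j<X$, are disjoint and $X|B|\ge1-1/X$.
\item[\rm(c)] For every interval $I\subset\T$ and every $y\in\T$,
\[
\big|\#\{0\le j<X:\ y+j\alpha\in I\}-X|I|\big|\le X^{1-1/\kappa}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
For either number, the convergents $p_i/q_i$ satisfy $q_{i+1}\le Cq_i^{\tau}$ for some $C,\tau\ge1$.

For (a), use the convergents of $\beta$ and choose $i$ with $q_i<X\le q_{i+1}$. Since $1/(2q_{i+1})<|q_i\beta-p_i|<1/q_{i+1}$, one of the vectors $\pm(-p_i,q_i)$ works.

For (b), use the convergents of $\alpha$ and take the least $i$ with $q_i\ge X^2$. Up to finitely many points, $\T$ is the disjoint union of two towers of open intervals for the rotation by $\alpha$, of heights $q_i$ and $q_{i+1}$. Cut each tower into blocks of $X$ consecutive levels, leaving fewer than $X$ levels over. Let $B$ consist of the bottom levels of the blocks. The proportion of each tower left over is at most $X/q_i\le1/X$.

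For (c), choose $i$ with $q_i\le\sqrt X<q_{i+1}$. By the Denjoy--Koksma inequality, the number of visits to $I$ in any $q_i$ consecutive steps differs from $q_i|I|$ by at most $2$. The total error is thus at most $2X/q_i+q_i=O(X^{1-1/(2\tau)})$.
\end{proof}

\subsection{Magnifying a small vector field}
For real $u\in C^\infty(\T^2)$ and $\varphi\in\T^2$, put $u_\varphi(x)=u(\varphi+x\nu)$. Let $[u]$ be the time-one map of $\dot x=u_\varphi(x)$. It is an increasing diffeomorphism of $\R$. We omit $\varphi$ from the notation; identities and inequalities between such maps are asserted for every $\varphi$. Products denote compositions. We have
\[
[-u]=[u]^{-1},\qquad |[u](x)-x|\le\sup|u|,
\]
and $[\delta](x)=x+\delta$ for a constant $\delta$.

Let $e_+(\varphi)=\pi^{-1}\cos^2\pi\varphi_1$ and $e_-(\varphi)=\pi^{-1}\sin^2\pi\varphi_1$. For $0\le s\le1$ put
\begin{equation}\label{Ds}
D_s=[\tfrac s2e_-]\,[se_+]\,[-se_-]\,[-\tfrac s2e_+],\qquad D=D_1 .
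\end{equation}
For integers $T\ge0$ and $R\ge1$ put
\begin{equation}\label{SA}
S_T^\pm(u)=D^{\pm T}[u]D^{\mp T},\qquad
A_{T,R}(u)=S_T^+(u)\big(S_T^-(u)S_T^+(u)\big)^R .
\end{equation}

\begin{lemma}\label{amplify}
Let $\delta=4^{-T}$. Then:
\begin{itemize}
\item[\rm(a)] $S^\pm_T(\delta se_\pm)=[se_\pm]$ for all $s\in\R$;
\item[\rm(b)] $A_{T,R}(-u)=A_{T,R}(u)^{-1}$ for all $u$;
\item[\rm(c)] $A_{T,R}(\delta)(x)\ge x+R-1$ for all $x\in\R$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (b) holds because $S^\pm_T(-u)=S^\pm_T(u)^{-1}$ and the sequence of signs in \eqref{SA} is a palindrome.

For (a) and (c), translate $x$ so that $\varphi_1=0$. All maps involved commute with $x\mapsto x+1$. In the coordinate $w=\tan\pi x$ the fields $e_+$ and $e_-$ are $\partial_w$ and $w^2\partial_w$. So $[se_+]$ acts by $w\mapsto w+s$, and $[se_-]$ by $w\mapsto w/(1-sw)$. Since
\[
\begin{pmatrix}1&0\\-\frac12&1\end{pmatrix}
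\begin{pmatrix}1&1\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\1&1\end{pmatrix}
\begin{pmatrix}1&-\frac12\\0&1\end{pmatrix}
=\begin{pmatrix}2&0\\0&\frac12\end{pmatrix},
\]
the map $D$ acts by $w\mapsto4w$. It pushes $e_+$ forward to $4e_+$ and $e_-$ to $e_-/4$. This gives (a).

The intervals $D^{-T}([-\frac14,\frac14])$ and $D^{T}([\frac14,\frac34])$ both have length $\frac2\pi\arctan\delta<\delta$. Translation by $\delta$ therefore takes the left endpoint of each beyond its right endpoint. Hence
\[
S_T^+(\delta)(-\tfrac14)\ge\tfrac14,\qquad S_T^-(\delta)(\tfrac14)\ge\tfrac34 .
\]
Thus $S_T^-(\delta)S_T^+(\delta)$ moves each point of $\Z-\frac14$ to the right by at least $1$. All the maps are increasing and $S^+_T(\delta)\ge\Id$, so (c) follows.
\end{proof}

\section{Proof of the main result}\label{proof}

For $F\in C^\infty(\T\times\T^2)$, $y\in\T$ and $m\ge0$, write
\[
\Phi_y^m=[F(y+(m-1)\alpha,\cdot)]\cdots[F(y+\alpha,\cdot)]\,[F(y,\cdot)] .
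\]
We deduce Theorem \ref{main} from a statement in discrete time.

\begin{proposition}\label{discrete}
Let $0<\eta<1/2$. There are $F\in C^\infty(\T\times\T^2)$ with $|F|\le1$, integers $Q_n\to\infty$, and open sets $Y_n\subset\T$ and $V_n^\pm\subset\T^2$, with $|Y_n|\ge1/20$ and $|V_n^\pm|=1/4$, such that
\begin{equation}\label{discretedrift}
\pm\big(\Phi_y^m(x)-x\big)\ge(1-\eta)m-4Q_n
\end{equation}
whenever $y\in Y_n$, $\varphi\in V_n^\pm$, $|x|\le Q_n^2/50$ and $0\le m\le Q_n^2/50$.
\end{proposition}

Step 1 carries out the deduction. Steps 2--7 prove the proposition.

\medskip
\noindent\textbf{Step 1: Reduction to Proposition \ref{discrete}.}
Suppose first that $\omega=(1,\alpha)$ and $\nu=(1,\beta)$. Choose $b\in C_c^\infty(0,1)$ with $0\le b\le1+\eta$ and $\int b=1$. Define a smooth function on $\T^2\times\T^2$ by
\[
g(\theta,\varphi)=b(\theta_1)\,F(\theta_2-\theta_1\alpha,\ \varphi),\qquad 0\le\theta_1<1 .
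\]
Then $|g|\le1+\eta$. Put $t_0=1-\theta_1$ and $y=\theta_2+t_0\alpha$. The map $\theta\mapsto y$ sends Lebesgue measure to Lebesgue measure, and the solutions of \eqref{ode} with right side $g$ satisfy
\[
x(t_0+m)=\Phi^m_y(x(t_0)).
\]
Let $n$ be large. On a set of phases of measure at least $1/80$, estimate \eqref{discretedrift} gives
\[
\pm(x(t)-x(0))\ge(1-\eta)t-5Q_n\qquad\text{for }|x(0)|\le Q_n^2/100,\quad 0\le t\le Q_n^2/100 .
\]
For each sign, the phases that lie in infinitely many of these sets form a set of measure at least $1/80$. They belong to $Z^\pm(g,1-\eta)$, as we see by taking $\Lambda=Q_n^{3/2}$. By Lemma \ref{zeroone}, both sets $Z^\pm(g,1-\eta)$ have full measure.

Now let $\omega,\nu$ be as in Theorem \ref{main}, and take $\alpha=\omega_2/\omega_1$ and $\beta=\nu_2/\nu_1$. Choose $\eta$ small. Then choose integers $\ell_1,\ell_2$ with $\ell_1\omega_1>0$ and $\ell_2\nu_1>0$ such that $\sigma=\ell_1\omega_1/(\ell_2\nu_1)$ satisfies
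\[
\frac c{1-\eta}<\sigma<\frac1{1+\eta}.
\]
Put $f(\theta,\varphi)=\sigma g(\ell_1\theta_1,\ell_1\theta_2,\ell_2\varphi_1,\ell_2\varphi_2)$, so that $|f|\le1$. The substitution $t'=\ell_1\omega_1t$, $x'=\ell_2\nu_1x$ turns \eqref{ode} into the equation just treated. The map between the tori of phases is a surjective homomorphism, so it preserves Lebesgue measure. Therefore both sets $Z^\pm(f,c)$ have full measure. They are dense $G_\delta$ sets by Lemma \ref{zeroone}, and Theorem \ref{main} follows.

\medskip
\noindent\textbf{Step 2: The inductive hypothesis.}
A \emph{stage} consists of the following data:
\begin{itemize}
\item a function $F\in C^\infty(\T\times\T^2)$, integers $N\ge3$ and $T\ge0$, and a vector $k\in\Z^2$ with $k\cdot\nu>0$;
\item a finite family $\cI$ of disjoint nondegenerate closed intervals in $\T$;
\item for each $I\in\cI$, a set of \emph{marks} $M_I\subset\{1,\dots,N-1\}$ with at least two elements;
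\item for each $u\in C^\infty(\T^2)$, an increasing diffeomorphism $W(u)$ of $\R$, depending on $\varphi$.
\end{itemize}
Let $m_I^+<m_I^-$ be the two smallest elements of $M_I$, and put
\[
J=\bigcup_{I\in\cI}I,\qquad \lambda=\frac1{k\cdot\nu},\qquad \delta=4^{-T},\qquad v=\lambda|J| .
\]
We call $x\in\R$ a \emph{node} if $k\cdot(\varphi+x\nu)\in\Z$. The nodes form an arithmetic progression with difference $\lambda$.

For $y\in J$, let $r(y)$ be the first return time to $J$ under rotation by $\alpha$. The points $y+j\alpha$, $0\le j<r(y)$, form the \emph{cycle} of $y$. For $M\subset\{0,\dots,r(y)-1\}$, let $\Psi_y(M,u)$ be the composition of the maps
\[
\big[F(y+j\alpha,\cdot)+\mathbf 1_M(j)\,u\big],\qquad 0\le j<r(y),
\]
applied in order of increasing $j$. We require:
\begin{enumerate}[label=(\roman*)]
\item $\#\cI\le N^{\kappa+1}$, $\lambda\le N$, $1/2\le v\le1$ and $|F|\le1$.
\item If $y\in I\in\cI$, then $\max M_I<r(y)$, and $F(y+j\alpha,\cdot)=0$ for $j\in M_I\cup\{0\}$.
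\item If $y\in I\in\cI$, then $\Psi_y(\{m_I^\pm\},u)=S_T^\pm(u)$ and $\Psi_y(M_I,u)=W(u)$ for all $u$.
\item $W(-u)=W(u)^{-1}$ for all $u$, and $W(\delta)(p)\ge p+\lambda$ for every node $p$.
\end{enumerate}
From now on $N$ is larger than a constant depending only on $\alpha$, $\beta$ and $\eta$.

We record some consequences. Taking $u=0$ in (iii) shows that the composition along any cycle is the identity.

By (iv), we also have $W(-\delta)(p)\le p-\lambda$ for every node $p$. Monotonicity then gives
\begin{equation}\label{iterate}
\pm\big(W(\pm\delta)^l(x)-x\big)\ge(l-1)\lambda\qquad(x\in\R,\ l\ge0).
\end{equation}

If $|u|\le1$, then all the fields in $\Psi_y(M_I,u)$ are bounded by $1$, by (i) and (ii). Moreover $u$ occurs only in the first $N$ steps. Hence
\begin{equation}\label{local}
|u|\le1\ \text{ and }\ u_\varphi\equiv\pm\delta\text{ on }[x-N,x+N]
\quad\Longrightarrow\quad W(u)(x)=W(\pm\delta)(x).
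\end{equation}

Finally, put $Q=N^{\kappa(\kappa+4)}$. Since $|J|\ge1/(2N)$, Lemma \ref{arith}(c) gives, for all $y\in\T$ and $m\ge Q$,
\begin{equation}\label{visits}
\big|\#\{0\le j<m:\ y+j\alpha\in J\}-m|J|\big|\le N^{\kappa+1}m^{1-1/\kappa}\le\frac m{N^3}\le\frac{m|J|}N .
\end{equation}

\medskip
\noindent\textbf{Step 3: The first stage.}
By Lemma \ref{arith}(a), choose $k$ with $\lambda$ as large as needed. Put $N=\lceil\lambda\rceil+1$, and take $B$ from Lemma \ref{arith}(b) with $X=N$. Shrink its intervals slightly to obtain a family $\cI$ of closed intervals with $N|J|\ge1-2/N$. Set
\[
F=0,\qquad T=0,\qquad M_I=\{1,\dots,N-1\},\qquad W(u)=[u]^{N-1}.
\]
Here $r(y)\ge N$, $\delta=1$ and $S_0^\pm(u)=[u]$. Conditions (i)--(iv) follow at once, with $1-4/N\le v\le1$.

\medskip
\noindent\textbf{Step 4: The next map $W'$.}
Suppose a stage is given. We mark the data of the next stage with primes. By Lemma \ref{arith}(a), choose $k'$ with
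\[
|k'|\le Q^{2\kappa},\qquad Q^2\le\lambda'\le Q^{2\kappa}.
\]
Put
\[
T'=N,\qquad R=6N+1,\qquad K=\Big\lceil\frac{\lambda'}{2\lambda}\Big\rceil,\qquad
N'=\Big\lceil\Big(1+\frac3N\Big)\frac{\lambda'}v\Big\rceil .
\]
With $E=2\kappa^2(\kappa+4)+1$, we have
\begin{equation}\label{growth}
N^2\le\lambda'\le N'\le3\lambda'\le N^E .
\end{equation}

Choose an odd smooth function $h:\T\to[-1,1]$ equal to $1$ on $[N/\lambda',\,1/2-N/\lambda']$, with $\|h\|_{C^r}\le C_r\lambda'^{\,r}$ for all $r$. Here and below, the constants $C_r$ do not depend on the stage. Define
\[
\chi(\varphi)=\delta\,h(k'\cdot\varphi),\qquad P=W(\chi)^K,\qquad A(u)=A_{T',R}(u),
\]
and
\begin{equation}\label{Wnew}
W'(u)=A(u)\,P^{-1}A(u)\,P\,A(u).
\end{equation}

We verify (iv). The identity $W'(-u)=W'(u)^{-1}$ follows from Lemma \ref{amplify}(b).

Let $p$ be a new node, and let $o=p+\lambda'/2$. Then $\chi_\varphi=\delta$ on $[p+N,o-N]$, and $\chi_\varphi=-\delta$ on $[o+N,p+\lambda'-N]$. By \eqref{local}, every old node $q\in[p+2N,o-2N]$ satisfies $W(\chi)(q)\ge q+\lambda$. Let $q_-$ and $q_+$ be the first and last of these nodes. Since $\lambda\le N$, we have $q_-\le p+3N$ and $q_+\ge o-3N$. Monotonicity and induction on $j$ give
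\[
W(\chi)^j(q_-)\ge\min(q_-+j\lambda,\ q_+).
\]
As $K\lambda\ge\lambda'/2$, it follows that $P(q_-)\ge q_+$. The same argument applies to the right of $o$, with the directions reversed. We obtain
\begin{equation}\label{lever}
P(p+3N)\ge o-3N,\qquad P(p+\lambda'-3N)\le o+3N .
\end{equation}

By Lemma \ref{amplify}(c), the map $A(\delta')$ moves every point to the right by at least $6N$. Apply the five factors of $W'(\delta')$ to $p$ in turn, and use \eqref{lever}. The successive images are at least
\[
p+3N,\qquad o-3N,\qquad o+3N,\qquad p+\lambda'-3N,\qquad p+\lambda' .
\]
This proves (iv) for the new stage.

We next split $W'(u)$ into factors that a single old cycle can produce. For $0\le s\le1$, let $W'_s(u)$ be obtained from \eqref{SA} and \eqref{Wnew} by replacing $D$ with $D_s$ and $P$ with $W(s\chi)^K$. Then
\begin{equation}\label{trivial}
W'_1(u)=W'(u),\qquad W'_s(0)=\Id\quad\text{for every }s .
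\end{equation}
The second identity will allow us to use cutoff functions without creating any error.

Expand $W'_s(u)$, without cancelling factors, by means of \eqref{Ds}, the identity $[u]^{-1}=[-u]$, and $W(s\chi)^{-1}=W(-s\chi)$. The result is a product $G_L\cdots G_1$. By Lemma \ref{amplify}(a), each factor has one of the forms
\begin{equation}\label{types}
[u],\qquad S_T^\pm(sw)\ \text{ with }w=\zeta\delta e_\pm,\ \zeta\in\{\pm\tfrac12,\pm1\},
\qquad W(sw)\ \text{ with }w=\pm\chi .
\end{equation}
The form of $G_l$ and its function $w=w_l$ do not depend on $s$ or $u$. Each copy of $A$ contributes $L_A=(2R+1)(8T'+1)\le100N^2$ factors. Therefore
\begin{equation}\label{length}
L+2=3L_A+2K+2\le300N^2+4+\frac{\lambda'}\lambda\le\Big(1+\frac1N\Big)\frac{\lambda'}\lambda .
\end{equation}

\medskip
\noindent\textbf{Step 5: The next function $F'$.}
Take $B$ from Lemma \ref{arith}(b) with $X=N'$. Remove from it the points $e-j\alpha$, where $e$ is an endpoint of an interval of $\cI$ and $0\le j<N'$. At most $N'^{\,\kappa}+2N^{\kappa+1}N'\le N'^{\,\kappa+1}$ open intervals remain. Put $\varrho=N'^{\,-\kappa-4}$, and let $B_i$ be those intervals whose length exceeds $2\varrho$.

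Let $B_i^*\subset B_i$ be the closed interval obtained by removing length $\varrho$ at each end. Choose $\psi_i\in C_c^\infty(B_i)$ with
\[
0\le\psi_i\le1,\qquad \psi_i=1\text{ on }B_i^*,\qquad \|\psi_i\|_{C^r}\le C_r\varrho^{-r}.
\]
The intervals $B_i+j\alpha$, for all $i$ and $0\le j<N'$, are pairwise disjoint.

Fix $i$. The times $j_0<j_1<\cdots$ in $[0,N')$ at which $y+j\alpha\in J$ are the same for all $y\in B_i$. So are the intervals $I_l\in\cI$ containing $y+j_l\alpha$. By \eqref{visits} and \eqref{length}, the number of these times is at least
\[
\Big(1-\frac1N\Big)N'|J|\ge\Big(1-\frac1N\Big)\Big(1+\frac3N\Big)\frac{\lambda'}\lambda\ge L+2 .
\]
In particular $j_{L+1}<N'$.

For $1\le l\le L$ we assign the factor $G_l$ to the cycle that starts at time $j_l$. Let $M^{(l)}$ be $\varnothing$, $\{m^\pm_{I_l}\}$ or $M_{I_l}$, according to which of the three forms in \eqref{types} this factor has. Define
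\begin{equation}\label{Fnew}
F'\big(y+(j_l+j)\alpha,\ \varphi\big)=\psi_i(y)\,w_l(\varphi)
\qquad(y\in B_i,\ 1\le l\le L,\ j\in M^{(l)}).
\end{equation}
Do this for every $i$, and put $F'=F$ elsewhere.

By (ii), the times $j_l+j$ lie strictly between $j_l$ and $j_{l+1}$. So the modified intervals are pairwise disjoint and do not meet $J$. Also by (ii), $F$ vanishes on them. It follows that $F'$ is smooth, that $|F'|\le1$, and that $F'$ vanishes on $J\times\T^2$. Since $\lambda'|k'|$ and $\varrho^{-1}$ are at most $N^{E(\kappa+4)}$, we have
\begin{equation}\label{increment}
\|F'-F\|_{C^r}\le C_r\,4^{-T}N^{E(\kappa+4)r}.
\end{equation}

Let $\cI'$ consist of the intervals $I'=B_i^*+j_0\alpha$, with marks
\[
M_{I'}=\{j_l-j_0:\ G_l\text{ has the form }[u]\}.
\]
The times $j_l$ here depend on $i$. Note that
\begin{equation}\label{nested}
J'\subset J,\qquad I'+j\alpha\subset J\quad(I'\in\cI',\ j\in M_{I'}).
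\end{equation}
An orbit starting in $B_i$ can meet $J'$ during its first $N'$ steps only at time $j_0$. Thus every new mark precedes the first return to $J'$, and (ii) holds.

We verify (iii). By \eqref{nested}, a new cycle is a concatenation of old cycles. The first of these is unmodified and gives the identity. Consider the next $L$ old cycles, with $u$ inserted at the new marks. If $G_l=[u]$, then $u$ is inserted at the first step of an unmodified old cycle, where $F$ vanishes, so this cycle gives $[u]$. In the other two cases the cycle gives $G_l$ with $s=1$, by \eqref{Fnew} and the old condition (iii). Together these $L$ cycles give $W'(u)$.

Each remaining old cycle in the new cycle is either unmodified or belongs to a run of $L$ cycles assigned at a later visit to some interval $B_{i'}$, say at the point $\tilde y$. No cycle of such a run starts in $J'$, so the whole run lies in the new cycle. Its composition is $W'_s(0)$ with $s=\psi_{i'}(\tilde y)$, which is the identity by \eqref{trivial}. Hence $\Psi'_y(M_{I'},u)=W'(u)$ for $y\in I'$.

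If $u$ is inserted at a single mark, the same argument gives the product \eqref{Wnew} with all other occurrences of $u$ replaced by $0$. By \eqref{SA}, this is $S^+_{T'}(u)$ for the first mark and $S^-_{T'}(u)$ for the second. This proves (iii).

It remains to estimate $v'=\lambda'|J'|$. We have
\[
1\ge N'|J'|\ge1-\frac1{N'}-2\varrho N'^{\,\kappa+2}\ge1-\frac2{N'},
\qquad \frac{\lambda'}v\le N'\le\Big(1+\frac4N\Big)\frac{\lambda'}v .
\]
Consequently
\begin{equation}\label{loss}
v-\frac5N\le v'\le v .
\end{equation}
We have now checked all of (i)--(iv) except the bound $v'\ge1/2$.

\medskip
\noindent\textbf{Step 6: Passage to the limit.}
Index the stages by $n\ge0$. Since $N_{n+1}\ge N_n^2$, Step 3 and \eqref{loss} give $v_n\ge1-14/N_0$. For large $N_0$ this exceeds $1/2$, so the induction continues indefinitely. We also take $N_0\ge15/\eta$, so that
\begin{equation}\label{finalspeed}
(1-1/N_n)\,v_n\ge1-\eta\qquad\text{for all }n .
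\end{equation}
For $n\ge1$ we have $T_n=N_{n-1}$ and $N_n\le N_{n-1}^E$. Thus \eqref{increment} yields
\begin{equation}\label{summable}
\|F_{n+1}-F_n\|_{C^r}\le C_r\,4^{-N_{n-1}}N_{n-1}^{E^2(\kappa+4)r}.
\end{equation}
The right side is summable for every $r$. So $F_n$ converges in $C^\infty$ to a function $F_\infty$ with $|F_\infty|\le1$. This will be the function in Proposition \ref{discrete}.

Call the points of the intervals $I+j\alpha$, with $I\in\cI_n$ and $j\in M_I$, the \emph{marked points} of stage $n$. The functions $F_{n+1}$ and $F_n$ differ only over these points. By \eqref{nested}, the marked points of every stage after $n+1$ lie in $J_{n+1}$. Hence
\begin{equation}\label{frozen}
F_\infty(y,\cdot)=F_{n+1}(y,\cdot)\quad\text{unless $y\in J_{n+1}$ or $y$ is a marked point of stage $n+1$.}
\end{equation}

\medskip
\noindent\textbf{Step 7: The drift.}
Fix $n$, and use unprimed and primed letters for stages $n$ and $n+1$. Put $Q_n=Q$ and
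\begin{gather*}
Y_n=\bigcup_i\ \bigcup_{Q\le j\le\lambda'/8}\big(\operatorname{int}B_i^*+j\alpha\big),\\
V_n^+=\{\varphi:\ k'\cdot\varphi\in(\tfrac18,\tfrac38)\bmod1\},\qquad
V_n^-=\{\varphi:\ k'\cdot\varphi\in(\tfrac58,\tfrac78)\bmod1\}.
\end{gather*}
Then $|V_n^\pm|=1/4$, and $|Y_n|\ge(\lambda'/8-Q)|J'|\ge v'/10\ge1/20$.

Let $y=y_0+j\alpha\in Y_n$, where $y_0\in B_i^*$ and $Q\le j\le\lambda'/8$. Let $\varphi\in V_n^\pm$, and let $|x|$ and $m$ be at most $Q^2/50\le\lambda'/50$. For $m<Q$, estimate \eqref{discretedrift} follows from $|F_\infty|\le1$. So assume $m\ge Q$.

The times $j,\dots,j+m$ lie in $[Q,\lambda'/5)$. By \eqref{visits}, the orbit of $y_0$ visits $J$ at least $Q/(4N)>L_A+1$ times before time $Q$. Since $|J|\le1/\lambda$, it visits $J$ at most $K$ times before time $\lambda'/5$. So every visit $j_l$ in $[j,j+m]$ has $L_A<l\le L_A+K$. By \eqref{Wnew}, the factor assigned to such a visit is $W(\chi)$. In particular this orbit segment contains no point of $J'$ and no new marked point. By \eqref{frozen}, $F_\infty=F'$ along it.

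During the $m$ steps the point $x$ stays in $[-\lambda'/25,\lambda'/25]$. By the choice of $V_n^\pm$, we have $\chi_\varphi=\pm\delta$ on $[-\lambda'/10,\lambda'/10]$. So, by \eqref{local}, each complete old cycle in the segment acts on the moving point as $W(\pm\delta)$.

Let $l$ now be the number of visits to $J$ at the times $j,\dots,j+m-1$. There are $l-1$ complete cycles between the first and the last visit. By \eqref{visits}, we have $l\ge(1-1/N)m|J|$, and at most $Q$ steps lie outside these cycles at either end. Each such step moves the point by at most $1$. From \eqref{iterate} and \eqref{finalspeed} we conclude that
\[
\pm\big(\Phi_y^m(x)-x\big)\ge(l-2)\lambda-2Q\ge\Big(1-\frac1N\Big)vm-4Q\ge(1-\eta)m-4Q .
\]
This proves Proposition \ref{discrete}, and with it Theorem \ref{main}.\qed

\section{Fronts without an effective speed}\label{sec:fronts}

\begin{proof}[Proof of Theorem \ref{fronts}]
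Let $z\in Z^+(f,c)\cap Z^-(f,c)$. Let $X(t,y)$ be the solution of \eqref{ode} with $X(0,y)=y$. On bounded time intervals, $\partial_yX$ is bounded above and below by positive constants. So the relation
\[
x_1=2t+X\big(t,u(t,x)\big)
\]
defines a smooth function $u$, which is Lipschitz on each strip $[0,t_0]\times\R^d$. It depends only on $(t,x_1)$, increases in $x_1$, and equals $x_1$ at $t=0$. By \eqref{speed}, it is constant along the curves $\dot x_1=a_z(t,x)$. Therefore $u_t+a_z|Du|=0$, and by uniqueness $u^\eps(t,x)=\eps u(t/\eps,x/\eps)$.

Fix $t>0$ and $x$, and put $y_\eps=u(t/\eps,x/\eps)$. Then
\[
u^\eps(t,x)=x_1-2t-\eps\big(X(t/\eps,y_\eps)-y_\eps\big),\qquad \eps|y_\eps|\le|x_1|+3t .
\]
Apply Definition \ref{def:drift} with tolerance $1/j$, and let $\Lambda_j^\pm\ge j$ be the resulting scales. For $\eps=1/\Lambda_j^\pm$ and $j\ge|x_1|+3t$, inequality \eqref{drift} reads
\[
\pm\,\eps\big(X(t/\eps,y_\eps)-y_\eps\big)>ct-1/j .
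\]
Letting $j\to\infty$ gives both assertions.
\end{proof}

\section{Homogenization outside a countable set}\label{sec:positive}

Call a Lipschitz path $\gamma$ in $\R^d$ \emph{$\mu$-admissible} if $|\dot\gamma(t)|\le a(t,\gamma(t))+\mu$ for almost every $t$. For $(s,y)\in\R\times\R^d$ and $t\ge0$, put
\[
\cR_\mu(s,y;t)=\{\gamma(s-t)-y:\ \gamma\text{ is $\mu$-admissible on }[s-t,s],\ \gamma(s)=y\}.
\]
The control representation of viscosity solutions \cite{BC} states that the solution of \eqref{hj} with speed $a+\mu$ is
\begin{equation}\label{control}
u^\eps_\mu(t,x)=\inf\big\{u_0(x+\eps\xi):\ \xi\in\cR_\mu(t/\eps,x/\eps;t/\eps)\big\}.
\end{equation}

Let $\mathcal V_\mu$ be the set of all limits of sequences $\xi_j/t_j$, where $t_j\to\infty$, $\xi_j\in\cR_\mu(s_j,y_j;t_j)$, and the points $(s_j,y_j)$ are arbitrary. Let $\cK_\mu$ be its convex hull. Both sets are compact, and they increase with $\mu$.

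\begin{lemma}\label{inner}
Let $-\inf a<\mu'<\mu$. Then $\operatorname{dist}\big(v,\,t^{-1}\cR_\mu(s,y;t)\big)\to0$ as $t\to\infty$, uniformly in $v\in\cK_{\mu'}$ and in $(s,y)$.
\end{lemma}

\begin{proof}
By almost periodicity, there is $\ell$ such that every ball of radius $\ell$ in $\R\times\R^d$ contains a vector $\mathbf p$ with $\sup|a(\cdot+\mathbf p)-a|\le\mu-\mu'$. Translation by such a vector takes $\mu'$-admissible paths to $\mu$-admissible paths.

Straight paths of speed at most $\inf a+\mu>0$ are $\mu$-admissible. Followed backward from a given point, they fill a cone. There is $\ell'$, independent of the point, such that the part of this cone reached within time $\ell'$ contains a ball of radius $\ell$. So from any point we can go backward, in time at most $\ell'$, to the terminal point of a $\mu$-admissible translate of any prescribed $\mu'$-admissible path.

Write $v\in\cK_{\mu'}$ as a finite convex combination $\sum b_iv_i$ with $v_i\in\mathcal V_{\mu'}$, and let $\eta>0$. Choose $\mu'$-admissible paths $\gamma_i$ of durations $t_i\ge\ell'/\eta$ whose backward displacements are within $\eta t_i$ of $t_iv_i$. Go backward from $(s,y)$ along $\lfloor b_it/(t_i+\ell')\rfloor$ translates of each $\gamma_i$, joined as above. Then stand still until time $s-t$. The total displacement is within $C\eta t+C\sum_it_i$ of $tv$, where $C$ depends only on $\sup a+\mu$.

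This proves the claim for each $v$, uniformly in $(s,y)$. Uniformity in $v$ follows from compactness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{positive}]
For each $p\in\mathbb Q^d$, the function $\mu\mapsto\max_{v\in\cK_\mu}p\cdot v$ is monotone. Outside a countable set of $\mu$, all these functions are continuous. For such $\mu$, the set $\cK_\mu$ is the closure of $\bigcup_{\mu'<\mu}\cK_{\mu'}$.

By the definition of $\mathcal V_\mu$, any neighbourhood of $\cK_\mu$ contains all the sets $t^{-1}\cR_\mu(s,y;t)$ once $t$ is large. Together with Lemma \ref{inner}, this shows that these sets converge to $\cK_\mu$ in the Hausdorff metric, uniformly in $(s,y)$. They are also uniformly bounded for $t>0$. By \eqref{control} and the uniform continuity of $u_0$,
\[
u^\eps_\mu(t,x)\longrightarrow\min_{v\in\cK_\mu}u_0(x+tv)
\]
uniformly on each strip $[0,t_0]\times\R^d$. The limit is the Hopf--Lax formula for the Hamiltonian $\overline H_\mu(p)=\max_{v\in\cK_\mu}(-p\cdot v)$.
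\end{proof}

\begin{proof}[Proof of Corollary \ref{jump}]
Take $u_0(x)=x_1$, so that $u_\mu^\eps(1,0)\to-\overline H_\mu(\mathbf e)$. By \eqref{control}, $u^\eps_\mu$ is non-increasing in $\mu$. Now compare with $\mu=0$ and apply Theorem \ref{fronts}.
\end{proof}

\section{Further remarks}

\subsection{Other equations}
Let $f$ be as in Theorem \ref{main}, and fix a typical phase. The proof in \S\ref{sec:fronts}, without the term $2t$, shows that the solutions of the transport equation
\[
u_t+f(\theta+t\omega/\eps,\ \varphi+x\nu/\eps)\,u_x=0,\qquad u(0,x)=x,
\]
do not converge as $\eps\to0$. Neither do the solutions of
\[
u_t+|Du|^2=f(\theta+t\omega/\eps,\ \varphi+u\nu/\eps),\qquad u(0,\cdot)=0,
\]
since these equal $\eps X(t/\eps,0)$. Equations with periodic dependence on $u/\eps$ were homogenized by Imbert and Monneau \cite{IM} and Barles \cite{Ba}.

\subsection{Regularity}
The functions $b$, $h$ and $\psi_i$ can be built from rescalings of one Gevrey step function of order $2$. Then \eqref{summable} holds with $C_r\le C^{r+1}(r!)^2$. Since $N^m\le m!\,e^N$ and $e<4$, the resulting $f$ belongs to a Gevrey class whose order depends only on $\kappa$. Our proof relies on compactly supported cutoffs, and it does not decide whether $f$ can be real analytic.

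\begin{thebibliography}{99}

\bibitem{AJ} J.~Aliste-Prieto and T.~J\"ager, \emph{Almost periodic structures and the semiconjugacy problem}, J. Differential Equations \textbf{252} (2012), 4988--5001.

\bibitem{AK} D.~V.~Anosov and A.~B.~Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. \textbf{23} (1970), 1--35.

\bibitem{BL} Y.~Bakhtin and L.~Li, \emph{Weakly mixing smooth planar vector field without asymptotic directions}, Proc. Amer. Math. Soc. \textbf{148} (2020).

\bibitem{BC} M.~Bardi and I.~Capuzzo-Dolcetta, \emph{Optimal control and viscosity solutions of Hamilton--Jacobi--Bellman equations}, Birkh\"auser, Boston, 1997.

\bibitem{Ba} G.~Barles, \emph{Some homogenization results for non-coercive Hamilton--Jacobi equations}, Calc. Var. Partial Differential Equations \textbf{30} (2007), 449--466.

\bibitem{BGH} P.~Berger, N.~Gourmelon and M.~Helfter, \emph{Every diffeomorphism is a total renormalization of a close to identity map}, Invent. Math. \textbf{239} (2025).

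\bibitem{CK} J.~Chaika and A.~Krishnan, \emph{Stationary coalescing walks on the lattice}, Probab. Theory Related Fields \textbf{175} (2019), 655--675.

\bibitem{He} M.~R.~Herman, \emph{Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2}, Comment. Math. Helv. \textbf{58} (1983), 453--502.

\bibitem{IM} C.~Imbert and R.~Monneau, \emph{Homogenization of first-order equations with $(u/\eps)$-periodic Hamiltonians. Part I: local equations}, Arch. Ration. Mech. Anal. \textbf{187} (2008), 49--89.

\bibitem{Is} H.~Ishii, \emph{Almost periodic homogenization of Hamilton--Jacobi equations}, in: International Conference on Differential Equations (Berlin, 1999), World Scientific, 2000, 600--605.

\bibitem{JST} W.~Jing, P.~E.~Souganidis and H.~V.~Tran, \emph{Large time average of reachable sets and applications to homogenization of interfaces moving with oscillatory spatio-temporal velocity}, Discrete Contin. Dyn. Syst. Ser. S \textbf{11} (2018), 915--939.

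\bibitem{JM} R.~Johnson and J.~Moser, \emph{The rotation number for almost periodic potentials}, Comm. Math. Phys. \textbf{84} (1982), 403--438.

\bibitem{Kw} J.~Kwapisz, \emph{Poincar\'e rotation number for maps of the real line with almost periodic displacement}, Nonlinearity \textbf{13} (2000), 1841--1854.

\bibitem{Sc} R.~W.~Schwab, \emph{Stochastic homogenization of Hamilton--Jacobi equations in stationary ergodic spatio-temporal media}, Indiana Univ. Math. J. \textbf{58} (2009), 537--581.

\bibitem{WY} Y.~Wang and J.~You, \emph{Examples of discontinuity of Lyapunov exponent in smooth quasiperiodic cocycles}, Duke Math. J. \textbf{162} (2013), 2363--2412.

\bibitem{Yo} L.-S.~Young, \emph{Lyapunov exponents for some quasi-periodic cocycles}, Ergodic Theory Dynam. Systems \textbf{17} (1997), 483--504.

\bibitem{Zi} B.~Ziliotto, \emph{Stochastic homogenization of nonconvex Hamilton--Jacobi equations: a counterexample}, Comm. Pure Appl. Math. \textbf{70} (2017), 1798--1809.

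\end{thebibliography}

\end{document}
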